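\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{ass}{Assumption}
\newtheorem{remark}{Remark}[section]
\newcounter{step}
\newenvironment{steps}{\begin{list}{\it Step\,\arabic{step}:}{\usecounter{step}}}{\end{list}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Sym}{\mathbb{S}_p}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\title{{\sc Bootstrapping the operator norm error of sample covariance operators: the sharp range of effective ranks}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $n$ independent observations in a Hilbert space and ask when the nonparametric bootstrap reproduces the distribution of the operator norm error of their sample covariance operator. Under a tenth moment condition and a non-degeneracy condition, and with no assumption on the shape of the spectrum, the expected Kolmogorov error is shown to be $O((r^{5/3}/n)^{1/16})$, where $r$ is the effective rank. The condition $r=o(n^{3/5})$ is necessary and sufficient for consistency uniformly over this class, and the exponent $3/5$ cannot be improved even for standard Gaussian data. Earlier results without eigenvalue decay required dimension $o(n^{1/9})$ or effective rank $o(n^{1/6})$. The proof works with weighted sums of tensor products and covers a range in which the Gaussian approximation is false. It rests on an anti-concentration inequality, at the Tracy--Widom scale, for arbitrary deformations of the Gaussian orthogonal ensemble. An operator norm test for the equality of two covariance operators is obtained as an application.

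\medskip\noindent
{\em Some key words:} {\sc Anti-concentration; Bootstrap; Covariance Operator; Effective Rank; Operator Norm.}
\end{abstract}

\section{\sc Introduction}
Covariance operators of functional and high-dimensional data are usually estimated by their sample versions. Let $X_1,\ldots,X_n$ be centered, independent and identically distributed (i.i.d.) elements of a Hilbert space, with covariance operator $\C$ and sample covariance operator $\widehat\C$. We are interested in the distribution of $T_n=\sqrt n\|\widehat\C-\C\|$, where $\|\cdot\|$ is the operator norm. Its quantiles give confidence balls for $\C$ and simultaneous confidence intervals for all eigenvalues. For Gaussian data, the order of magnitude of $T_n/\|\C\|$ is determined by $n$ and the effective rank $r=\tr(\C)/\|\C\|$; see Koltchinskii and Lounici (2017).

\medskip
The distribution of $T_n$ involves the whole spectrum of $\C$ and the higher order moments of the data, so it is natural to estimate it by the bootstrap. How large $r$ may be for this to work has remained unknown, and Lopes (2022, Section 2) poses the open question of bounding the bootstrap error through a parameter such as $r$, without a decay profile for the eigenvalues. We give such a bound and show that the threshold for consistency is $r=o(n^{3/5})$.

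\medskip
Our two-sample test relies on an idea that Pilavakis, Paparoditis and Sapatinas (2019) used for Hilbert--Schmidt tests on functional time series. They regard $\C$ as the mean of the tensor products $X_i\otimes X_i$, and they resample and recenter these products, so that the pseudo elements need not be tensor products of any observations. In our proof, the centered tensor products are given random signed weights and Gaussian operators are added to them, in such a way that three moments are preserved. Both $T_n$ and its bootstrap version are then compared with the norm of the resulting sum. Matching three moments with a law that has a Gaussian component is a device of Deng and Zhang (2020) and Zhilova (2020) for sums of vectors. To smooth the largest eigenvalue we use the barrier of Batson, Spielman and Srivastava (2012), which Srivastava and Vershynin (2013) applied to sample covariance matrices.

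\medskip
The comparison is useful only if the norm is not too concentrated. We therefore first prove that, for every symmetric $p\times p$ matrix $A$, the largest eigenvalue of $A+W$ is unlikely to fall in any given interval of length $o(p^{-1/6})$. Here $W$ belongs to the Gaussian orthogonal ensemble (GOE). The inequality has a dimension-free form, which lets the effective rank take the place of $p$.

\medskip
Several bootstrap results for $T_n$ are available. Han, Xu and Zhou (2018) proved consistency of a Gaussian multiplier bootstrap for sub-Gaussian vectors of dimension $p=o(n^{1/9})$, up to logarithms. Giessing (2023) treated a Gaussian process bootstrap for $r=o(n^{1/6})$. Lopes, Erichson and Mahoney (2023) and Lopes (2022) obtained rates for the nonparametric bootstrap when the $j$-th eigenvalue of $\C$ is of order $j^{-2\beta}$ with $\beta>1/2$, in which case $r$ is bounded. These results pass through a Gaussian approximation, and Remark~\ref{rem:clt} shows that this route cannot lead beyond $n^{3/7}$. When $p$ is proportional to $n$, the usual resampling schemes are unreliable for extreme eigenvalues; see El Karoui and Purdom (2019) and Xie (2026). For $p$ at least of order $n$ and independent components, Zhang, Jiang and Yao (2024) instead simulate Gaussian samples from a specified covariance matrix.

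\medskip
Section~\ref{sec:main} contains the assumptions and the main results. Section~\ref{sec:test} deals with the two-sample problem and Section~\ref{sec:ex} with examples. All proofs are in Section~\ref{sec:proofs}.

\section{\sc Bootstrapping the operator norm}\label{sec:main}
\subsection{\sc Preliminaries and Assumptions}
Let $X$ be a centered random element of a real separable Hilbert space $\mathcal H$, with $0<\E\|X\|^2<\infty$. We write $x\otimes y=\langle x,\cdot\rangle y$, $\C=\E(X\otimes X)$ and $r=r(\C)=\tr(\C)/\|\C\|$. The Hilbert--Schmidt norm is $\|\cdot\|_{HS}$. Both $\mathcal H$ and the law of $X$ may depend on $n$, but the constants $L,\kappa>0$ below may not.

\begin{ass}\label{as}
For all $x\in\mathcal H$ and all self-adjoint operators $A$ of finite rank,
\begin{enumerate}[label=(\roman*)]
\item $\E\langle X,x\rangle^{10}\le L^{10}\langle\C x,x\rangle^5$;
\item $\Var\langle X,AX\rangle\ge\kappa\|\C^{1/2}A\C^{1/2}\|_{HS}^2$.
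\end{enumerate}
\end{ass}

Condition (i) is much weaker than sub-Gaussianity and involves no independence of coordinates. Condition (ii) is the lower bound in Assumption 2.1(c) of Lopes (2022). Giessing (2023) requires a variance lower bound only for $A$ of rank one. Section~\ref{sec:ex} shows that (ii) can always be enforced by differencing.

\subsection{\sc The Range of Validity of the Bootstrap}
Let $\mathbb X_n=\{X_1,\ldots,X_n\}$ consist of i.i.d. copies of $X$. In terms of tensor products, the nonparametric bootstrap reads as follows.
\begin{steps}
\item Compute $\Y_i=X_i\otimes X_i$ and $\widehat\C=n^{-1}\sum_{i=1}^n\Y_i$.
\item Draw $\Y_1^*,\ldots,\Y_n^*$ with replacement from $\Y_1,\ldots,\Y_n$, and let $\widehat\C^*$ be their mean.
\item Estimate the law of $T_n=\sqrt n\|\widehat\C-\C\|$ by the conditional law of $T_n^*=\sqrt n\|\widehat\C^*-\widehat\C\|$.
\end{steps}
The error of this procedure is
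$$
\rho_n=\sup_{t\in\mathbb R}\big|P(T_n^*\le t\mid\mathbb X_n)-P(T_n\le t)\big|.
$$

\begin{thm}\label{thm:main}
Under Assumption~\ref{as} there is a constant $C$, depending only on $L$ and $\kappa$, such that for all $n$,
$$
\E\rho_n\le C\big(r^{5/3}/n\big)^{1/16}.
$$
\end{thm}

The next theorem shows that the resulting range cannot be enlarged, and that stronger tail conditions would not improve its exponent.

\begin{thm}\label{thm:sharp}
\begin{enumerate}[label=(\roman*)]
\item Fix $L\ge3$ and $0<\kappa\le2$, and let $r_n\ge1$. The supremum of $\E\rho_n$ over all laws satisfying Assumption~\ref{as} and $r\le r_n$ tends to zero if and only if $r_n=o(n^{3/5})$.
\item If $X\sim N(0,I_p)$, $p/n^{3/5}\to\infty$ and $p=o(n/\log^2n)$, then $\rho_n\to1$ in probability.
\end{enumerate}
\end{thm}

\begin{remark}\label{rem:clt}
Let $X\sim N(0,I_p)$ with $p\le n$. The centered Gaussian matrix with the covariance of $S=\sqrt n(\widehat\C-I_p)$ is a GOE matrix $W$. Writing $\lambda_1$ for the largest eigenvalue, Theorems 1 and 2 of Ledoux and Rider (2010) give, as $p\to\infty$,
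\begin{equation}\label{eq:LR}
\|W\|=2\sqrt p+O_P(p^{-1/6}),\qquad \lambda_1(S)=2\sqrt p+p/\sqrt n+O_P(p^{-1/6}).
\end{equation}
The Gaussian approximation of $T_n$ therefore fails once $p/n^{3/7}\to\infty$. The bootstrap reproduces the term $p/\sqrt n$ because its centered weights have third moment close to one. Their fourth moment is close to four. This causes a shift of order $p^{3/2}/n$, which reaches the scale $p^{-1/6}$ at $p=n^{3/5}$.
\end{remark}

\begin{remark}
We do not claim that the outer exponent $1/16$ is optimal. For rapidly decaying eigenvalues, the rate of Lopes (2022) is faster. Serially dependent observations are not treated here.
\end{remark}

\section{\sc Testing equality of covariance operators}\label{sec:test}
Consider two independent samples $\mathbb X=\{X_{l,i}:\ l=1,2,\ i=1,\ldots,n_l\}$, each i.i.d. and centered, with covariance operators $\C_1$ and $\C_2$. Put $M=n_1+n_2$, $n=\min(n_1,n_2)$ and $r=\max_l r(\C_l)$. We test $H_0:\C_1=\C_2$ by means of
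$$
U_M=\sqrt{n_1n_2/M}\,\|\widehat\C_1-\widehat\C_2\|.
$$

\subsection{\sc The Testing Procedure}
Critical values come from the scheme of Pilavakis {\em et al.} (2019), with blocks of length one.
\begin{steps}
\item Compute $\Y_{l,i}=X_{l,i}\otimes X_{l,i}$, the group means $\widehat\C_l$ and the pooled mean $\overline\Y_M$.
\item For each $l$, draw $\Y^*_{l,1},\ldots,\Y^*_{l,n_l}$ with replacement from the operators $\Y_{l,i}-\widehat\C_l+\overline\Y_M$, $i=1,\ldots,n_l$. Let $\overline\Y_l^*$ be their mean.
\item Put $U_M^*=\sqrt{n_1n_2/M}\,\|\overline\Y_1^*-\overline\Y_2^*\|$. For a fixed $\alpha\in(0,1)$, reject $H_0$ if $U_M$ exceeds the conditional $(1-\alpha)$-quantile of $U_M^*$.
\end{steps}

\subsection{\sc Validity of the Testing Procedure}
\begin{thm}\label{thm:test}
Let both populations satisfy Assumption~\ref{as}.
\begin{enumerate}[label=(\roman*)]
\item Under $H_0$, with $C$ depending only on $L$ and $\kappa$,
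$$
\E\sup_t\big|P(U_M^*\le t\mid\mathbb X)-P(U_M\le t)\big|\le C\big(r^{5/3}/n\big)^{1/16}.
$$
\item If $r=o(n^{3/5})$ and $\sqrt{n/r}\,\|\C_1-\C_2\|/\max_l\|\C_l\|\to\infty$, then the power tends to one.
\end{enumerate}
\end{thm}

\begin{remark}
Since resampling takes place within groups, the higher order moments of the two populations may differ. The ratio $n_1/n_2$ is unrestricted.
\end{remark}

\section{\sc Examples}\label{sec:ex}
\subsection{\sc Models and Spectra}
Suppose that the standardized principal component scores $z_j$ of $X$ are independent, with $\sup_j\E z_j^{10}<\infty$ and $\inf_j\Var(z_j^2)>0$. Then Assumption~\ref{as} follows from Rosenthal's inequality and the formula $\Var(z^\top Az)=2\sum_{j\ne k}A_{jk}^2+\sum_j\Var(z_j^2)A_{jj}^2$. It also holds, with $\kappa=2$, for a Gaussian element multiplied by an independent scalar with a fixed non-zero law and ten moments. To see this, condition on the scalar.

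If $\C$ has eigenvalues of order $j^{-2\beta}$, $j\le p$, with $0\le\beta<1/2$, then $r$ is of order $p^{1-2\beta}$. When $p$ is proportional to $n$, the bootstrap is thus consistent for every $\beta>1/5$. The earlier results for such spectra required $\beta>1/2$.

\subsection{\sc Unknown Means}
Suppose that the mean is unknown and that the centered observations satisfy only Assumption~\ref{as}(i). The differences $X_i'=(X_{2i}-X_{2i-1})/\sqrt2$ are centered, have covariance $\C$ and satisfy (i) with $\sqrt2L$. Taking the mean to be zero, as we may, we find
$$
\Var\langle X_1',AX_1'\rangle=\tfrac12\Var\langle X_1,AX_1\rangle+\|\C^{1/2}A\C^{1/2}\|_{HS}^2.
$$
So (ii) holds with $\kappa=1$. For the estimator based on these differences, Theorems~\ref{thm:main} and~\ref{thm:test} hold under the moment condition alone.

\section{\sc Appendix: Proofs}\label{sec:proofs}
Let $\Sym$ be the space of symmetric $p\times p$ matrices with inner product $\langle A,B\rangle=\tr(AB)$. Inequalities between matrices refer to the positive semidefinite order. The GOE matrix $W$ is centered Gaussian with $\E\langle W,A\rangle^2=2\|A\|_{HS}^2$. For $H\in\Sym$ with eigenvalues $\lambda_1\ge\dots\ge\lambda_p$, put
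$$
m_H(z)=\tr(z-H)^{-1}\quad(z>\lambda_1),\qquad \chi(H)=\sum_{j\ge2}\frac1{\lambda_1-\lambda_j}.
$$
Where $\lambda_1$ is simple, $\nabla\lambda_1=vv^\top$, with $v$ a corresponding unit eigenvector. The constants $C$ depend at most on $L$ and $\kappa$.

We begin with three lemmas. The first is the anti-concentration inequality. Its part (a), with $x=2\sqrt p$, gives $\mu\le2\sqrt p$, and hence the scale $p^{-1/6}$ in part (b).

\begin{lemma}\label{lem:anti}
Let $A\in\Sym$ and $\mu=\E\chi(A+W)$. Then
\begin{enumerate}[label=(\alph*)]
\item $\mu\le x/2+2m_A(\lambda_1(A)+x)$ for every $x>0$;
\item $P(\lambda_1(A+W)\in J)\le2|J|^{1/2}(1+\mu)^{1/6}$ for every interval $J$ of length $|J|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Sudakov--Fernique inequality states that, of two Gaussian processes with the same mean function, the one with larger increment variances has the larger expected supremum (Adler and Taylor, 2007, Theorem 2.2.3). For unit vectors $x,y$,
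$$
\E(x^\top Wx-y^\top Wy)^2=4(1-\langle x,y\rangle^2)\le4\|x-y\|^2.
$$
We may therefore compare $x^\top Wx$ with $2\langle g,x\rangle$, $g\sim N(0,I_p)$, as in Davidson and Szarek (2001). For fixed $H$, $s\ge0$ and $z>\lambda_1(H)$, this gives
\begin{equation}\label{eq:up}
\E\lambda_1(H+sW)\le z+\E\sup_{x\in\mathbb R^p}\{2s\langle g,x\rangle-x^\top(z-H)x\}=z+s^2m_H(z).
\end{equation}

From now on let $H=A+W$. The function $\lambda_1$ is convex and Lipschitz, so its distributional Laplacian is a non-negative measure. On the open set of full measure where $\lambda_1$ is simple, this measure has density $\chi$, by second order perturbation theory. Gaussian integration by parts thus yields $\E\langle W,\nabla\lambda_1(H)\rangle\ge2\mu$. By convexity,
\begin{equation}\label{eq:low}
\E\lambda_1(A+(1+\tau)W)\ge\E\lambda_1(H)+2\tau\mu,\qquad\tau>0.
\end{equation}
Part (a) follows from \eqref{eq:low} with $\tau=1$, from $\E\lambda_1(H)\ge\lambda_1(A)$, and from \eqref{eq:up} applied to $A$ with $s=2$.

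For (b), let $\eta=(1+\mu)^{-1/3}$, $\tau=\eta^2$ and $s^2=2\tau+\tau^2$. Put
$$
R=(\lambda_1+\eta-H)^{-1},\qquad q=\tr R^2,\qquad D=\sum_{j\ge2}\frac{\eta}{(\lambda_1-\lambda_j)(\lambda_1-\lambda_j+\eta)},
$$
so that $\tr R=\eta^{-1}+\chi(H)-D$. The matrix $A+(1+\tau)W$ has the law of $H+sW'$, with $W'$ an independent copy of $W$. Apply \eqref{eq:up} conditionally on $H$, with $z=\lambda_1+\eta$, and compare with \eqref{eq:low}. We get $2\tau\mu\le\eta+s^2(\eta^{-1}+\mu-\E D)$, whence
$$
\E D\le\frac{\eta}{2\tau}+\frac1\eta+\frac{\tau\mu}2\le\frac2\eta.
$$
Since $q\le\eta^{-2}+D/\eta$, it follows that
\begin{equation}\label{eq:q}
\E q\le3\eta^{-2}.
\end{equation}

Consider the Lipschitz vector field $V=R/q$ on $\Sym$. It satisfies $\|V\|_{HS}^2=1/q\le1$ and $\langle\nabla\lambda_1,V\rangle=1/(\eta q)$. The derivative of $R$ is the linear map $Y\mapsto RYR-(v^\top Yv)R^2$, whose Hilbert--Schmidt norm is at most $2q$. The derivative of the inversion $R\mapsto R/\|R\|_{HS}^2$ is $1/q$ times an isometry. Hence $\|\nabla V\|_{HS}\le2$ almost everywhere.

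Let $\Xi=\langle W,V\rangle/2-\operatorname{div}V$. Integration by parts, in orthonormal coordinates of $\Sym$, gives
$$
\E\Xi^2=\tfrac12\E\|V\|_{HS}^2+\E\sum_{j,k}\partial_jV_k\,\partial_kV_j\le\tfrac92,\qquad
\E\frac{\psi'(\lambda_1)}{\eta q}=\E[\psi(\lambda_1)\Xi]
$$
for bounded Lipschitz $\psi$. Choose $\psi'=\mathbf 1_J$ and $|\psi|\le|J|/2$. By the Cauchy--Schwarz inequality and \eqref{eq:q},
$$
P(\lambda_1\in J)^2\le\E\frac{\mathbf 1_J(\lambda_1)}{\eta q}\;\E(\eta q)\le\frac{|J|}2\sqrt{\frac92}\cdot\frac3\eta\le\frac{4|J|}{\eta}.
$$
This is (b).
\end{proof}

For $\theta>0$, let $u_\theta(H)$ be the unique $u>\lambda_1(H)$ with $m_H(u)=\theta$. It is a smooth function of $H$, by the implicit function theorem. Put $\ell_\theta=2u_{2\theta}-u_\theta$.

\begin{lemma}\label{lem:soft}
\begin{enumerate}[label=(\alph*)]
\item $0\le\lambda_1-\ell_\theta\le u_\theta-\lambda_1$.
\item Let $R=(u_\theta(H)-H)^{-1}$ have eigenvalues $R_j$, and put $q=\tr R^2$, $\alpha_j=R_j/\theta$ and $\beta_j=R_j^2/q$. For $Y\in\Sym$, written in an eigenbasis of $H$, define $\xi\ge0$ by
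$$
\xi^2=\sum_j\beta_jY_{jj}^2+\sum_{j,k}(\alpha_j+\beta_j)\alpha_kY_{jk}^2.
$$
Then, for $1\le k\le4$ and real $s$ with $|s|\theta\xi\le1/40$,
$$
\Big|\frac{d^k}{ds^k}u_\theta(H+sY)\Big|\le C\theta^{k-1}\xi^k.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The ratio $(u_\theta-\lambda_j)/(u_{2\theta}-\lambda_j)$ is largest for $j=1$. Hence $2\theta\le\theta(u_\theta-\lambda_1)/(u_{2\theta}-\lambda_1)$, that is, $\ell_\theta\le\lambda_1$. The other inequality follows from $u_{2\theta}>\lambda_1$.

(b) We may assume $\xi>0$. Let $s,\zeta$ be complex with $|s|\theta\xi\le1/20$ and $|\zeta|\le1/(8\theta)$. Put $\widetilde Y=R^{1/2}YR^{1/2}$. We have
$$
\|R\|\le\theta,\qquad\|\widetilde Y\|\le\theta\xi,\qquad\|R^{1/2}\widetilde Y\|_{HS}^2\le q\theta\xi^2,\qquad\sum_jR_j^2|Y_{jj}|\le q\xi.
$$
Thus $D=(I+\zeta R)^{-1}$ and $Q=(I+\zeta R-s\widetilde Y)^{-1}$ exist, with $\|D-I\|\le1/7$ and $\|Q\|\le2$. Let
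$$
f(\zeta,s)=\tr(u_\theta(H)+\zeta-H-sY)^{-1}-\theta=\tr(RQ)-\theta.
$$
From $Q=D+sD\widetilde YD+s^2D\widetilde YQ\widetilde YD$ and $\tr(RD)=\theta-\zeta\tr(R^2D)$, we obtain
$$
|f(\zeta,s)+\zeta q|\le\frac{|\zeta|q}7+\frac{64}{49}\big(|s|\xi+2|s|^2\theta\xi^2\big)q<\frac q{10\theta}.
$$
By Rouch\'e's theorem, $f(\cdot,s)$ has exactly one zero $\zeta(s)$ in $|\zeta|<1/(8\theta)$. This zero is simple, and so analytic in $s$. For real $s$ it is real, by uniqueness, and $I+\zeta(s)R-s\widetilde Y$ is positive definite. Therefore $u_\theta(H+sY)=u_\theta(H)+\zeta(s)$. Cauchy's estimates on discs of radius $1/(40\theta\xi)$ finish the proof.
\end{proof}

Fix a smooth non-increasing function $\varphi$ that equals one on $(-\infty,0]$ and zero on $[1,\infty)$, with $|\varphi'|\le2$. For $B\in\Sym$ and $\theta,\delta>0$, define
$$
\Psi^-(S)=\prod_{\pm}\varphi\Big(\frac{u_\theta(\pm S-B)}\delta+1\Big),\qquad
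\Psi^+(S)=\prod_{\pm}\varphi\Big(\frac{\ell_\theta(\pm S-B)}\delta\Big).
$$
By Lemma~\ref{lem:soft}(a),
\begin{gather}
\Psi^-(S)\le\mathbf 1\{-B\le S\le B\}\le\Psi^+(S),\label{eq:sand}\\
\Psi^+(S)-\Psi^-(S)\le\sum_{H=\pm S-B}\big[\mathbf 1\{|\lambda_1(H)|\le2\delta\}+\mathbf 1\{u_\theta(H)-\lambda_1(H)>\delta\}\big].\label{eq:gap}
\end{gather}
We say that a random matrix $Y$ has {\em size} at most $b$ if $\E|x^\top Yx|^5\le b^5$ for all unit vectors $x$. A pair of matrices has size at most $b$ if both members do.

\begin{lemma}\label{lem:swap}
Let $\theta\delta\ge1$, $k\in\{2,4\}$ and $\Psi\in\{\Psi^-,\Psi^+\}$. Let $\Phi(S,S')$ be either $\Psi(S)$ or $\Psi(S)\Psi(S')$. Let $(V_i)$ and $(\widetilde V_i)$ be two finite sequences, each consisting of independent random pairs in $\Sym^2$. Suppose that $V_i$ and $\widetilde V_i$ have size at most $b_i$, and that their entries have the same joint moments of all orders less than $k$. Then
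$$
\Big|\E\Phi\Big(\sum_iV_i\Big)-\E\Phi\Big(\sum_i\widetilde V_i\Big)\Big|\le C\sum_i\big(\theta^{k-1}\delta^{-1}b_i^k+\theta^5b_i^5\big).
$$
On the right, indices for which $V_i$ and $\widetilde V_i$ have the same law may be omitted.
\end{lemma}

\begin{proof}
Fix $\mathbf S\in\Sym^2$, and let $V$ be a random pair of size at most $b$. The function $h(s)=\Phi(\mathbf S+sV)$ is built from at most eight functions of the type in Lemma~\ref{lem:soft}(b), with parameter $\theta$ or $2\theta$. Let $\xi$ be the sum of the corresponding quantities. By polarization, the entries of $V$ in any fixed orthonormal basis have $L^5$ norm at most $b$. Since $(\alpha_j)$ and $(\beta_j)$ are probability vectors, Minkowski's inequality gives $\E\xi^5\le Cb^5$.

By the chain rule and $\theta\delta\ge1$,
$$
|h^{(j)}(s)|\le C\sum_{i=1}^j\delta^{-i}\theta^{j-i}\xi^j\le C\frac{(\theta\xi)^j}{\theta\delta},\qquad1\le j\le4,\quad|s|\theta\xi\le1/40.
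$$
Consequently,
$$
\Big|h(1)-\sum_{j<k}\frac{h^{(j)}(0)}{j!}\Big|\le C\frac{(\theta\xi)^k}{\theta\delta}+C(\theta\xi)^5.
$$
If $\theta\xi\le1/40$, this is Taylor's formula. Otherwise the second term on the right bounds $|h(1)-h(0)|\le1$, and the first bounds the derivatives at zero.

Now take the two sequences independent and replace $V_i$ by $\widetilde V_i$ one index at a time, conditioning on the sum $\mathbf S$ of the other terms. The expectations of the Taylor polynomials cancel, and the remainders give the stated bound.
\end{proof}

We also need the usual coupling of multinomial and Poisson weights. Draw an infinite i.i.d. uniform sequence from $\{1,\ldots,n\}$, and let $\nu$ be an independent Poisson$(n)$ variable. Let $N_i$ and $P_i$ count the occurrences of $i$ among the first $n$ and the first $\nu$ draws, respectively. The $P_i$ are i.i.d. Poisson$(1)$, and
\begin{equation}\label{eq:couple}
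\E\big[(1+N_i+P_i)^5\mathbf 1\{N_i\ne P_i\}\big]\le Cn^{-1/2}.
\end{equation}
Indeed, given $\nu$, the variables $N_i\wedge P_i$ and $|N_i-P_i|$ are independent binomials. The first has mean at most one, and the second has mean $x=|\nu-n|/n$. The integrand is at most $C(1+N_i\wedge P_i)^5|N_i-P_i|^5$, so its expectation is at most $C\E(x+x^5)\le Cn^{-1/2}$.

\begin{proof}[\bf Proof of Theorems~\ref{thm:main} and~\ref{thm:test}(i)]
{\em Reduction to matrices.} Project the data on the first $p$ eigenvectors of $\C$. This preserves Assumption~\ref{as} and does not increase $r$. As $p$ grows, the statistic and its bootstrap version increase to their unprojected values, so their distribution functions converge at every point. By Fatou's lemma and scaling, we may assume that $\C=\operatorname{diag}(c_1,\ldots,c_p)$, with $1=c_1\ge\dots\ge c_p>0$ and $r=\sum_jc_j$.

Index all observations by $i$, and put $Y_i=\C^{-1/2}(X_i\otimes X_i)\C^{-1/2}-I$. These matrices are independent and centered, have size at most $L^2+1$, and satisfy $\Var\langle Y_i,A\rangle\ge\kappa\|A\|_{HS}^2$. For one sample let $a_i=n^{-1/2}$. For two samples let $a_i=(-1)^{l-1}\sqrt{n_1n_2/M}/n_l$ in group $l$. In both cases $\sum_ia_i^2=1$ and $|a_i|\le n^{-1/2}$. With $N_i$ the number of times that observation $i$ is resampled, put
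$$
S=\sum_ia_iY_i,\qquad S^*=\sum_ia_i(N_i-1)Y_i.
$$
The statistic is $\|\C^{1/2}S\C^{1/2}\|$, and its bootstrap version is $\|\C^{1/2}S^*\C^{1/2}\|$. Denote their distribution functions by $F$ and $F^*$, the latter conditional on the data. Note that
$$
\|\C^{1/2}S\C^{1/2}\|\le t\iff-B\le S\le B,\qquad B=t\C^{-1}.
$$
We may assume that $\gamma=(r^{5/3}/n)^{1/16}<1$. Let $\Psi_t^\pm$ be the functions in \eqref{eq:sand} for this $B$, and choose
$$
\theta=2\gamma^{-7/3}r^{1/2},\qquad\delta=\gamma^{7/3}r^{-1/6},\qquad t_0=\gamma r^{1/2}.
$$
Then $\theta\delta\ge2$ and
\begin{equation}\label{eq:par}
\frac{\theta}{\delta\sqrt n}+\frac{\theta^3}{\delta n}+\frac{\theta^5}{n^{3/2}}\le C\big(\gamma^{10/3}+\gamma^{20/3}+\gamma^{37/3}\big)\le C\gamma^3.
\end{equation}

\medskip
{\em Comparison with a sum having a Gaussian part.} Let $G_i$ be centered Gaussian with the covariance of $Y_i$. Let $\omega_i$ be twice a centered Poisson$(1/8)$ variable, so that $\E\omega_i^2=1/2$ and $\E\omega_i^3=1$. Taking all these variables independent, put
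$$
\widehat Y_i=G_i/\sqrt2+\omega_iY_i,\qquad\widehat S=\sum_ia_i\widehat Y_i.
$$
The matrix $\widehat Y_i$ has size at most $C$ and the same first three moments as $Y_i$. For $\Psi=\Psi_t^\pm$, Lemma~\ref{lem:swap} with $k=4$ and \eqref{eq:par} give
\begin{equation}\label{eq:c1}
|\E\Psi(S)-\E\Psi(\widehat S)|\le C\gamma^3.
\end{equation}

For the conditional law we use two independent resamples, a device going back to Hoeffding (1952). Let $(N_i,P_i)$ be the coupled weights, constructed separately in each group, and let $(N_i',P_i')$ be an independent copy of this array. Let $\widehat Y_i'$ be independent copies of the $\widehat Y_i$. Consider the three sequences of pairs
$$
a_i\big((N_i-1)Y_i,(N_i'-1)Y_i\big),\qquad a_i\big((P_i-1)Y_i,(P_i'-1)Y_i\big),\qquad a_i(\widehat Y_i,\widehat Y_i').
$$
Given all weights, the first two sequences consist of independent centered pairs, which coincide unless $N_i\ne P_i$ or $N_i'\ne P_i'$. Apply Lemma~\ref{lem:swap} conditionally, with $k=2$, and then use \eqref{eq:couple}. The two values of $\E\Phi$ differ by at most $C\{\theta/(\delta\sqrt n)+\theta^5n^{-3/2}\}$.

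Unconditionally, the second and third sequences consist of independent pairs with the same moments up to order three. This holds because $P_i-1$ and $P_i'-1$ are independent and have moments $0,1,1$. Lemma~\ref{lem:swap} therefore applies with $k=4$.

Write $\E^*$ for expectation given the data, and $\psi=\E\Psi(\widehat S)$. The two choices of $\Phi$ and \eqref{eq:par} show that the first two moments of $\E^*\Psi(S^*)$ are within $C\gamma^3$ of $\psi$ and $\psi^2$. Hence
\begin{equation}\label{eq:c2}
\E\big(\E^*\Psi(S^*)-\E\Psi(\widehat S)\big)^2\le C\gamma^3.
\end{equation}

\medskip
{\em Removing the smoothing.} By the variance lower bound, we can write $\widehat S=\sigma W+S_0$ in law, with $\sigma=\sqrt\kappa/2$ and $S_0$ centered and independent of $W$. The entries of $S_0$ have second moments at most $C$. So $h=\|\C^{1/2}S_0\C^{1/2}\|_{HS}$ and $y=|(S_0)_{11}|$ satisfy $\E h\le Cr$ and $\E y\le C$.

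Let $t\ge t_0$ and $A=S_0-t\C^{-1}$. Then $\lambda_1(A)\ge A_{11}\ge-t-y$. The number $k$ of eigenvalues of $\C^{1/2}S_0\C^{1/2}$ above $t/2$ is at most $4h^2/t^2$. Thus $A$ is bounded above by $-(t/2)\C^{-1}$ plus a matrix of rank $k$, and Weyl's inequality gives $\lambda_{k+j}(A)\le-t/(2c_j)$ for $j\le p-k$. It follows that
$$
\lambda_1(A)-\lambda_{k+j}(A)\ge\frac t{4c_j}\qquad\text{whenever}\quad c_j\le\frac t{4(t+y)}.
$$
At most $4r(1+y/t)$ indices $j$ violate the last condition. With $k'=4h^2/t^2+4r(1+y/t)$, we conclude that
$$
m_A(\lambda_1(A)+x)\le k'/x+4r/t,\qquad x>0.
$$
Take $x=\sqrt{k'}$, and apply Lemma~\ref{lem:anti}(a) conditionally on $S_0$, after dividing by $\sigma$. For $H=A+\sigma W=\widehat S-B$, this yields
$$
\E\chi(H)\le C\,\E\big(h/t+\sqrt r+y+r/t\big)\le C\sqrt r/\gamma.
$$
Lemma~\ref{lem:anti}(b) and Jensen's inequality now give
$$
P(|\lambda_1(H)|\le2\delta)\le C\delta^{1/2}(\sqrt r/\gamma)^{1/6}=C\gamma.
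$$
If $u_\theta(H)-\lambda_1(H)>\delta$, then $\theta\le\delta^{-1}+\chi(H)$, and so $\chi(H)\ge\theta/2$. By Markov's inequality, this has probability at most $C\gamma$. The same arguments apply to $-\widehat S-B$. By \eqref{eq:gap},
\begin{equation}\label{eq:c3}
\E\Psi_t^+(\widehat S)-\E\Psi_t^-(\widehat S)\le C\gamma,\qquad t\ge t_0.
\end{equation}

\medskip
{\em Uniformity in $t$.} Let $\widehat F$ be the distribution function of $\widehat T=\|\C^{1/2}\widehat S\C^{1/2}\|$. It is continuous, since $\widehat S$ has a density. We have $\widehat T^2\ge\sum_jc_j\widehat S_{j1}^2$. Given $S_0$, the $\widehat S_{j1}$ are independent Gaussian variables with variances at least $\sigma^2$. Therefore
$$
\widehat F(t_0)\le e\,\E e^{-\widehat T^2/t_0^2}\le e\prod_j(1+2\sigma^2c_j/t_0^2)^{-1/2}\le e(2\sigma^2r/t_0^2)^{-1/2}\le C\gamma.
$$
Choose $t_0<t_1<\dots<t_J$, with $J\le1/\gamma$, such that $\widehat F$ increases by at most $\gamma$ between consecutive points and after $t_J$. By monotonicity, \eqref{eq:sand} and \eqref{eq:c3},
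$$
\sup_t|F^*(t)-\widehat F(t)|\le C\gamma+\max_{j,\pm}\big|\E^*\Psi^\pm_{t_j}(S^*)-\E\Psi^\pm_{t_j}(\widehat S)\big|.
$$
By \eqref{eq:c2}, the maximum has expectation at most $\{2(J+1)C\gamma^3\}^{1/2}\le C\gamma$. In the same way, \eqref{eq:c1} gives $\sup_t|F(t)-\widehat F(t)|\le C\gamma$. The triangle inequality completes the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:test}(ii)]
Consider one sample, reduced to matrices as above. For $b\ge2$, take $\theta=\sqrt r$, $t=b\sqrt r$, $\delta=t/2$ and $B=t\C^{-1}$. Then $m_{-B}(-\delta)\le2r/t\le\theta$, so $u_\theta(-B)\le-\delta$ and $\Psi^-(0)=1$. Compare $S$ with zero by Lemma~\ref{lem:swap} with $k=2$, and do the same for $S^*$ conditionally on the weights. We obtain
$$
P(T_n>b\sqrt r)+P(T_n^*>b\sqrt r)\le C/b+C(r^{5/3}/n)^{3/2}.
$$
Apply this to each group, and let $w=\sqrt r\max_l\|\C_l\|$. By the triangle inequality $U_M^*=O_P(w)$, so the critical value is $O_P(w)$. On the other hand, $U_M\ge\sqrt{n/2}\,\|\C_1-\C_2\|-O_P(w)$, and the assertion follows.
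\end{proof}

For Theorem~\ref{thm:sharp} we need a lower bound on the largest eigenvalue of a weighted Wishart matrix. It comes from an integration by parts identity of the kind known as a loop equation.

\begin{lemma}\label{lem:edge}
Let $g_1,\ldots,g_n$ be i.i.d. $N(0,I_p)$ and $\theta=15\sqrt p$. Let the real numbers $d_i$ satisfy $1/2\le\sum_id_i^2\le2$ and $\theta\max_i|d_i|\le1/4$. Put
$$
H=\sum_id_i(g_ig_i^\top-I),\qquad K(m)=\frac pm+\sum_i\frac{d_i^2m}{1-d_im},\qquad\Lambda=\min_{0<m\le\theta}K(m).
$$
Then $P(\lambda_1(H)\le\Lambda-3\eta)\le C/(\sqrt p\,\eta^3)$ for $0<\eta\le\sqrt p$.
\end{lemma}

\begin{proof}
More than $p$ of the $d_i$ are non-zero. The polynomial map $(g_i)\mapsto H$ has surjective derivative when $p$ of the corresponding $g_i$ form a basis, so $H$ has a density. Let
$$
z=\max\{\lambda_1(H)+\eta,u_\theta(H)\},\quad R=(z-H)^{-1},\quad m=\tr R,\quad q=\tr R^2.
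$$
Then $\|R\|\le m\le\theta$, $\|R\|\le1/\eta$ and $q\le\theta/\eta$. The function $z$ is Lipschitz in $H$. Almost everywhere, its gradient $\Gamma$ is $vv^\top$ or $R^2/q$. So $\Gamma\ge0$, $\tr\Gamma=1$, $\Gamma$ commutes with $R$, and $\nabla m=R^2-q\Gamma$.

Let $\phi=\varphi((\lambda_1-\Lambda)/\eta+3)$, and let $\phi'$ be its derivative in $\lambda_1$. Put $w_i=(1-d_im)^{-1}\in[4/5,4/3]$ and $y_i=g_i^\top Rg_i$. For a function $f$ of $H$ we have $\nabla_{g_i}f=2d_i(\nabla f)g_i$, and
$$
\operatorname{div}_{g_i}(Rg_i)=m+d_imy_i+d_ig_i^\top(R^2-2\Gamma R^2)g_i.
$$
Integration by parts in $g_i$, applied to the field $\phi w_iRg_i$, therefore gives
$$
\E[\phi y_i]=\E[\phi w_im]+d_i\E[g_i^\top Q_ig_i],
$$
where
$$
Q_i=w_i\big\{\phi(R^2-2\Gamma R^2)+2\phi'vv^\top R+2\phi d_iw_i(R^3-q\Gamma R)\big\}.
$$
Multiply by $d_i$, sum over $i$, and use $\sum_id_i(y_i-m)=\tr(RH)=zm-p$. The result is
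\begin{equation}\label{eq:loop}
\E\big[\phi\,m(K(m)-z)\big]=-\sum_id_i^2\E[g_i^\top Q_ig_i].
\end{equation}

Since $2|d_i|w_i\theta\le1$, we have $R^2+2d_iw_iR^3\ge0$, and so $Q_i\ge-C\eta^{-2}(\Gamma+vv^\top)$. The right side of \eqref{eq:loop} is thus at most $C\eta^{-2}\E\|\sum_id_i^2g_ig_i^\top\|$. The matrix with rows $d_ig_i^\top$ has expected norm at most $(\sum_id_i^2)^{1/2}+\sqrt p\max_i|d_i|$, by Chevet's inequality. The variance of its norm is at most $\max_id_i^2$, by the Gaussian Poincar\'e inequality. Hence the right side of \eqref{eq:loop} is at most $C\eta^{-2}$.

For the left side, note that $\Lambda\le K(\sqrt p)\le4\sqrt p\le K(\theta)-p/\theta$. Suppose that $\phi>0$, so that $\lambda_1\le\Lambda-2\eta$. Either $z=\lambda_1+\eta\le\Lambda-\eta$, or $m=\theta$ and $z\le\lambda_1+p/\theta$. In both cases $K(m)-z\ge\eta$ and $z\le5\sqrt p$. As $mK(m)\ge p$,
$$
m(K(m)-z)\ge p\,\frac{K(m)-z}{K(m)}\ge\frac{p\eta}{\eta+5\sqrt p}\ge\frac{\eta\sqrt p}6.
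$$
Thus $\E\phi\le C/(\sqrt p\,\eta^3)$, which proves the lemma.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:sharp}]
We use the fact that, for $p\le n$, the singular values of an $n\times p$ standard Gaussian matrix lie within $\sqrt p+x$ of $\sqrt n$ with probability at least $1-2e^{-x^2/2}$ (Davidson and Szarek, 2001, Theorem II.13).

\medskip
(ii) Put $\Lambda_0=2\sqrt p+p/\sqrt n$, $\Delta=p^{3/2}/n$ and $t_n=\Lambda_0+\Delta/30$. Let $S=\sqrt n(\widehat\C-I)$. By \eqref{eq:LR}, $\lambda_1(S)=\Lambda_0+o_P(\Delta)$. By the singular value bound, $\lambda_1(-S)\le2\sqrt p+O_P(1)$. Since $p/\sqrt n\to\infty$, we get $P(T_n\le t_n)\to1$.

Given the weights, $T_n^*=\|H\|$, with $H$ as in Lemma~\ref{lem:edge} and $d_i=(N_i-1)/\sqrt n$. Since $\max_iN_i=O_P(\log n)$, we have $\theta\max_i|d_i|=o_P(1)$. By \eqref{eq:couple},
$$
\sum_id_i^2=1+O_P(n^{-1/2}),\qquad\sum_id_i^3=n^{-1/2}+O_P(n^{-1}),\qquad\sum_id_i^4=\frac{4+o_P(1)}n.
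$$
So the conditions of the lemma hold with probability tending to one. Uniformly in $0<m\le\theta$,
$$
K(m)=\frac pm+m+\frac{m^2}{\sqrt n}+(4+o_P(1))\frac{m^3}n+O_P(\sqrt{p/n}).
$$
With $x=1/m-1/\sqrt n>0$, we also have
$$
\frac pm+m+\frac{m^2}{\sqrt n}+(1+o(1))\frac{m^3}n=\frac pm+\frac m{1-m/\sqrt n}=px+\frac1x+\frac p{\sqrt n}\ge\Lambda_0.
$$
Since $\sqrt{p/n}=o(\Delta)$, with probability tending to one $K(m)\ge\Lambda_0+\Delta/15$ on $[\sqrt p/3,\theta]$. For smaller $m$, the same follows from $K(m)\ge p/m\ge3\sqrt p$. Lemma~\ref{lem:edge} with $\eta=\Delta/90$ now gives
$$
P(T_n^*\le t_n)\le o(1)+Cn^3/p^5\to0.
$$
Hence $P(T_n^*\le t_n\mid\mathbb X_n)\to0$ and $\rho_n\to1$, in probability.

\medskip
(i) Sufficiency is Theorem~\ref{thm:main}. If $r_n\ne o(n^{3/5})$, then $p=\lfloor cn^{3/5}\rfloor\le r_n$ along a subsequence, for some $c>0$. Let $X=\zeta g$, with $g\sim N(0,I_p)$ and $\zeta>0$ independent. Let $\zeta^2$ equal $4\sqrt{n/p}$ with probability $\varepsilon/n$, and one otherwise. Fix $\varepsilon\in(0,1/10]$ so small that, for large $n$,
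$$
\E\zeta^{10}\le1+4^5\varepsilon n^{3/2}p^{-5/2}\le2.
$$
Then Assumption~\ref{as} holds with $L=3$ and $\kappa=2$. Moreover, $r=p$ and $\C=\{1+O((np)^{-1/2})\}I$.

With probability at least $9/10$, all $\zeta_i$ equal one. The singular value bound therefore gives $P(T_n\le3\sqrt p)\ge9/10-o(1)$.

With probability tending to $\varepsilon e^{-\varepsilon}$, exactly one $\zeta_i$ differs from one. Condition on this event and on the index, say $i=1$, and let $x=g_1/\|g_1\|$. Then
$$
T_n^*\ge\Big|\frac1{\sqrt n}\sum_i(N_i-1)(\langle X_i,x\rangle^2-1)\Big|\ge(4+o_P(1))\sqrt p\,|N_1-1|-O_P(1),
$$
because the normalized sum over $i\ge2$ has second moment at most two. Since $P(N_1=1)\to e^{-1}$, on this event $P(T_n^*\le3\sqrt p\mid\mathbb X_n)\le e^{-1}+o_P(1)$. As $9/10-e^{-1}>1/2$, we conclude that $\liminf\E\rho_n\ge\varepsilon e^{-\varepsilon}/2$ along the subsequence.
\end{proof}

\section*{\sc References}
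\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{0pt}}
\small
\item Adler, R.J. and Taylor, J.E. (2007). {\em Random Fields and Geometry}. Springer.
\item Batson, J., Spielman, D.A. and Srivastava, N. (2012). Twice-Ramanujan sparsifiers. {\em SIAM J. Comput.} {\bf 41}, 1704--1721.
\item Davidson, K.R. and Szarek, S.J. (2001). Local operator theory, random matrices and Banach spaces. In {\em Handbook of the Geometry of Banach Spaces}, Vol. I, 317--366. North-Holland.
\item Deng, H. and Zhang, C.-H. (2020). Beyond Gaussian approximation: bootstrap for maxima of sums of independent random vectors. {\em Ann. Statist.} {\bf 48}, 3643--3671.
\item El Karoui, N. and Purdom, E. (2019). The non-parametric bootstrap and spectral analysis in moderate and high-dimension. {\em Proc. Mach. Learn. Res.} {\bf 89}, 2115--2124.
\item Giessing, A. (2023). Gaussian and bootstrap approximations for suprema of empirical processes. arXiv:2309.01307.
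\item Han, F., Xu, S. and Zhou, W.-X. (2018). On Gaussian comparison inequality and its application to spectral analysis of large random matrices. {\em Bernoulli} {\bf 24}, 1787--1833.
\item Hoeffding, W. (1952). The large-sample power of tests based on permutations of observations. {\em Ann. Math. Statist.} {\bf 23}, 169--192.
\item Koltchinskii, V. and Lounici, K. (2017). Concentration inequalities and moment bounds for sample covariance operators. {\em Bernoulli} {\bf 23}, 110--133.
\item Ledoux, M. and Rider, B. (2010). Small deviations for beta ensembles. {\em Electron. J. Probab.} {\bf 15}, 1319--1343.
\item Lopes, M.E. (2022). Improved rates of bootstrap approximation for the operator norm: a coordinate-free approach. arXiv:2208.03050.
\item Lopes, M.E., Erichson, N.B. and Mahoney, M.W. (2023). Bootstrapping the operator norm in high dimensions: error estimation for covariance matrices and sketching. {\em Bernoulli} {\bf 29}, 428--450.
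\item Pilavakis, D., Paparoditis, E. and Sapatinas, T. (2019). Testing equality of autocovariance operators for functional time series. arXiv:1901.08535.
\item Srivastava, N. and Vershynin, R. (2013). Covariance estimation for distributions with $2+\varepsilon$ moments. {\em Ann. Probab.} {\bf 41}, 3081--3111.
\item Xie, J. (2026). Multiplier bootstrap and edge phase transitions of high-dimensional covariance matrices. arXiv:2608.15053.
\item Zhang, G., Jiang, D. and Yao, F. (2024). Universal bootstrap for spectral statistics: beyond Gaussian approximation. arXiv:2412.20019.
\item Zhilova, M. (2020). Nonclassical Berry--Esseen inequalities and accuracy of the bootstrap. {\em Ann. Statist.} {\bf 48}, 1922--1939.
\end{list}

\end{document}
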